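\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Recurrence and the van der Corput property]
{The gap between recurrence and the van der Corput property in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every van der Corput set is a set of recurrence, and Bourgain showed that the converse is false. We determine, up to powers of a logarithm, how large the quantitative gap between the two properties can be. We construct a set $D\subset\Z^d$ such that the subsets of $\{1,\dots,N\}^d$ with no difference in $D$ have at most $(\log N)^{O(1)}$ elements, although the method of van der Corput, Kamae and Mend\`es France cannot give a better bound than $N^d/(\log N)^{O(1)}$. The construction also yields circulant graphs on $N$ vertices whose Lov\'asz theta number exceeds their independence number by a factor $N/(\log N)^{O(1)}$.
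\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

How much of the recurrence of a set can be detected by positive-definite sequences? This question underlies the theory of van der Corput sets, as developed by Kamae and Mend\`es France \cite{KMF} and Ruzsa \cite{Ru} in $\Z$, and by Bergelson and Lesigne \cite{BL} in $\Z^d$. We give a quantitative answer, in the worst case.

Let $D$ be a symmetric subset of $\Z^d\setminus\{0\}$. It is a \emph{set of recurrence} if every subset of $\Z^d$ of positive upper density has two elements whose difference is in $D$. It is a \emph{van der Corput set} (vdC set) if a family of real numbers $(x_m)$ is uniformly distributed mod 1 as soon as $(x_{m+n}-x_m)_m$ is, for every $n\in D$. Equivalently, no probability measure on $\T^d$ whose Fourier transform vanishes on $D$ has an atom at $0$ (see \cite[\S1.2]{BL}). Each of the two properties is measured by a constant. We write $|n|$ for the supremum norm of $n\in\Z^d$.

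\begin{definition*}
For $N\geq1$, let $\alpha(D,N)$ be the largest cardinality of a set $A\subset\{1,\dots,N\}^d$ such that $(A-A)\cap D=\emptyset$. Let $\gamma(D,N)$ be the supremum of $\sigma(\{0\})$ over the probability measures $\sigma$ on $\T^d$ such that
\[
\widehat\sigma(n)=0\qquad\text{for all } n\in D \text{ with } |n|<N .
\]
Let $\gamma^+(D,N)$ be the same supremum, restricted to the measures which also satisfy $\widehat\sigma\geq0$ on $\Z^d$.
\end{definition*}

The set $D$ is a set of recurrence if and only if $\alpha(D,N)=o(N^d)$, and it is a vdC set if and only if $\gamma(D,N)\to0$. The theorem of Kamae and Mend\`es France that vdC sets are sets of recurrence is expressed by the inequality
\begin{equation}\label{basic}
\alpha(D,N)\leq(2N)^d\,\gamma^+(D,N)\leq(2N)^d\,\gamma(D,N).
\end{equation}
The bound given by $\gamma^+$ is Delsarte's linear programming bound. Inequality \eqref{basic} can be very efficient. It is the basis of Green's power saving for sets with no difference of the form $p-1$, $p$ prime \cite{Gr}, and it has recently given a power saving for the cubes \cite{FLMMR}. We refer to \cite[Chapter 2]{Mo} and \cite{MR} for systematic comparisons of these constants.

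Ruzsa asked whether the two properties are equivalent, and Bourgain \cite{Bo} showed that they are not. Bourgain's example was refined by Mountakis \cite{Mou} and by Farhangi \cite{Fa}. On the other hand, the ``nice'' versions of the two properties do coincide \cite{FRM}. So the ratio
\[
N^d\gamma(D,N)/\alpha(D,N),
\]
which is trivially at most $N^d$, can be unbounded. It can even reach a small power of $N$. Indeed, the sets with no square difference satisfy a power saving bound \cite{OA}, while a lower bound of Fan and Lott (see the introduction of \cite{FLMMR}) shows that \eqref{basic} cannot give one. In the groups $(\Z/2\Z)^n$, a gap of the same kind follows from the theorem of Frankl and R\"odl \cite{FrR}.

We prove that the trivial bound is essentially attained, by a single set and at all scales.

\begin{mainthm}\label{A}
There is an absolute constant $C$ with the following property. For every $d\geq1$ there exist a symmetric set $D\subset\Z^d\setminus\{0\}$ and $K>0$ such that, for all $N\geq3$,
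\[
\alpha(D,N)\leq K(\log N)^{C}
\qquad\text{and}\qquad
\gamma(D,N)\geq\gamma^+(D,N)\geq\frac1{K(\log N)^{C}} .
\]
\end{mainthm}

As far as recurrence is concerned, this set is thus as good as the whole of $\Z^d\setminus\{0\}$, up to logarithmic factors. Yet positive-definiteness detects only a logarithmic saving over the trivial bound. The theorem is best possible apart from the value of $C$, since every set satisfies $\alpha(D,N)+1/\gamma(D,N)\geq d\log_2N$ (Proposition \ref{elementary}).

The analogue of \eqref{basic} for a finite graph $G$ is Lov\'asz's inequality $\alpha(G)\leq\vartheta(G)$ between the independence number and the theta number \cite{Lo}. The analogue of Delsarte's bound is Schrijver's number $\vartheta'(G)\leq\vartheta(G)$ \cite{Sc}. The largest gap that we know of in the literature is due to Feige \cite{Fe}, who constructed graphs on $N$ vertices with $\vartheta(G)/\alpha(G)\geq N/2^{O(\sqrt{\log N})}$. Feige, Langberg and Schechtman \cite{FLS} obtained a gap $N/(\log N)^{O(1)}$ for a weaker relaxation, the vector chromatic number, which is defined by inequalities instead of exact orthogonality relations. Both constructions select vertices at random, so the resulting graphs are not translation invariant. We obtain the gap $N/(\log N)^{O(1)}$ for $\vartheta$ itself, in every large cyclic group.

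\begin{mainthm}\label{B}
There is an absolute constant $C$ such that, for every large enough $N$, some Cayley graph $G$ of $\Z/N\Z$ satisfies
\[
\alpha(G)\leq(\log N)^{C}
\qquad\text{and}\qquad
\vartheta(G)\geq\vartheta'(G)\geq\frac N{(\log N)^{C}} .
\]
\end{mainthm}

Both theorems follow from the next one, which is the core of the paper.

\begin{mainthm}\label{C}
For every large enough integer $\ell$ there is an even, periodic, positive-definite function $\Psi:\Z\to\Z$ such that
\begin{itemize}
\item $\Psi(0)\leq\ell^{487}$;
\item if $A$ is contained in a set of at most $e^\ell$ consecutive integers and $|A|\geq\ell^{225}$, then $\Psi(a-a')=-1$ for some $a,a'\in A$.
\end{itemize}
\end{mainthm}

The difficulty is that $\Psi$ has to take one \emph{exact} value on every difference set. A random integer valued function would do so, but it becomes positive-definite only after a huge mass has been added at the origin. We use instead a sum of two layers of random functions of small prime periods.
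\begin{itemize}
\item The \emph{fine layer} is a sum of sparse random $\{0,1\}$-valued functions. It carries enough randomness to hit an exact value. To make it positive-definite we must add a peak on the multiples of each period. These peaks are larger than the fluctuations of the layer, so a set $A$ lying in a single class modulo several periods escapes it.
\item The \emph{coarse layer} is a sum of random cosines. Its fluctuations are large enough to compensate for the peaks of the fine layer, and its own peaks are negligible.
\end{itemize}
The use of many prime moduli goes back to Bourgain \cite{Bo} (see also \cite{Fa}). The reduction to subsets with many distinct differences, followed by a union bound, is standard in the study of random Cayley graphs (see \cite{Al}). The coarse layer is analysed by a multiplicative form of Lindeberg's replacement argument.

The construction is probabilistic, and we have not tried to optimize the exponents. We also stress that the set in Theorem \ref{A} is a vdC set, although a very inefficient one. This is unavoidable (Remark \ref{unavoidable}). We do not determine how small $\alpha(D,N)$ can be when $D$ is not a vdC set at all.

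Section \ref{constants} contains the elementary facts on the constants. Theorem \ref{C} is proved in Section \ref{construction}, Theorem \ref{A} in Section \ref{Zd}, and Theorem \ref{B} in Section \ref{cyclic}. Section \ref{questions} lists some open questions.

We write $e(t)=e^{2\pi it}$ and $\widehat\sigma(n)=\int e(n\cdot x)\,d\sigma(x)$. The letter $c$ denotes positive absolute constants, and the constants in the notation $O(\cdot)$ are absolute. Sums and products of positive-definite functions are positive-definite, and a periodic function is positive-definite if and only if its Fourier coefficients are nonnegative.

\section{Recurrence constants and van der Corput constants}\label{constants}

In this section $D$ is a symmetric subset of $\Z^d\setminus\{0\}$. We fix $N$ and write $\alpha$, $\gamma$, $\gamma^+$ for the three constants. The arguments are classical.

\subsection{Two inequalities}

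\begin{proposition}\label{elementary}
Inequality \eqref{basic} holds. Moreover,
\[
\alpha+\frac1\gamma\geq d\log_2N
\qquad\text{and}\qquad
\alpha+1\geq N^{d\gamma}.
\]
\end{proposition}

\begin{proof}
Let $A\subset\{1,\dots,N\}^d$ have $\alpha$ elements and no difference in $D$. The periodic set $A'=A+2N\Z^d$ has density $\delta=\alpha/(2N)^d$, and it has no difference $n\in D$ with $|n|<N$. The density of $A'\cap(A'-n)$, divided by $\delta$, is a nonnegative positive-definite function of $n$. It has value $1$ at the origin and mean value $\delta$, so it is the Fourier transform of a probability measure with mass $\delta$ at $0$. This proves \eqref{basic}, and shows that $\gamma>0$.

Join two points of $\{1,\dots,N\}^d$ when their difference is in $D$. If $J$ is a clique of this graph and $\sigma$ is as in the definition of $\gamma$, then
\[
|J|^2\sigma(\{0\})\leq\int\Big|\sum_{n\in J}e(n\cdot x)\Big|^2d\sigma(x)=|J| .
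\]
So the cliques have at most $k=\lfloor1/\gamma\rfloor$ vertices. The Erd\H os--Szekeres bound for Ramsey numbers now gives
\[
N^d<\binom{\alpha+k}{k}\leq\min\big\{2^{\alpha+k},(\alpha+1)^k\big\}. \qedhere
\]
\end{proof}

\begin{remark}\label{unavoidable}
By the last inequality of the proposition, a set such that $\alpha(D,N)=N^{o(1)}$ is necessarily a vdC set.
\end{remark}

\subsection{Interpretation of the constants}

The next statement translates Theorem \ref{A} into the languages of ergodic theory and of trigonometric polynomials.

\begin{proposition}\label{meaning}
\begin{enumerate}
\item Let $(T_n)$ be a measure preserving action of $\Z^d$ on a probability space $(X,\mu)$. If $\mu(E)>\alpha/N^d$, then $\mu(E\cap T_nE)>0$ for some $n\in D$ with $|n|<N$.
\item Let $R(x)=\sum_na_ne(n\cdot x)$ be a nonnegative trigonometric polynomial with real coefficients and $R(0)=1$. Suppose that every $n\neq0$ with $a_n>0$ belongs to $D$ and satisfies $|n|<N$. Then $a_0\geq\gamma^+$.
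\end{enumerate}
\end{proposition}

\begin{proof}
(1) The set $\{m\in\{1,\dots,N\}^d:T_mx\in E\}$ has $N^d\mu(E)>\alpha$ elements on average. For all $x$ in a set of positive measure, it therefore has a difference in $D$. Since there are finitely many pairs of points, one of them occurs with positive probability.

(2) If $\sigma$ is as in the definition of $\gamma^+$, then
\[
a_0\geq\sum_na_n\widehat\sigma(n)=\int R\,d\sigma\geq\sigma(\{0\}). \qedhere
\]
\end{proof}

For the set of Theorem \ref{A}, every set of measure greater than $K(\log N)^C/N^d$ thus returns to itself at some time $n\in D$ with $|n|<N$. In contrast, every generalized van der Corput inequality in the sense of \cite[\S1.4]{BL} which uses only these times has a diagonal coefficient $a_0\geq K^{-1}(\log N)^{-C}$.

\section{A positive-definite function with a large level set}\label{construction}

In this section we prove Theorem \ref{C}. The integer $\ell$ is assumed to be large enough. By translation, it suffices to consider subsets of $I=[1,e^\ell]\cap\Z$. We shall repeatedly use the following fact:
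\begin{equation}\label{omega}
\text{\emph{an integer $n$ with $0<|n|\leq2e^\ell$ has at most $\ell$ odd prime divisors.}}
\end{equation}

\subsection{The construction}

Put
\[
M=\ell^{62},\quad W=\ell^{65},\quad h=\ell W,\quad S=\ell^2W,\quad P=\ell^{420},\quad \beta=\frac{W^2}{P}=\ell^{-290}.
\]
Let $\cQ$ be the set of the first $M$ odd primes, and $\cP$ the set of the first $P$ odd primes. By Chebyshev's estimate, $\max\cQ\leq\ell M$ and $\max\cP\leq\ell P$.

\subsubsection{The coarse layer}
For $q\in\cQ$, choose $a_q$ uniformly in $\Z/q\Z$, these choices being independent. Define
\[
u_q(n)=\Big\lfloor S\sqrt{2/M}\,\cos\frac{2\pi a_qn}q\Big\rfloor+q\,\one_{q\Z}(n),
\qquad U=\sum_{q\in\cQ}u_q ,
\]
and
\[
X(n)=\sqrt{2/M}\,\sum_{q\in\cQ}\cos\frac{2\pi a_qn}q .
\]
By \eqref{omega}, for $0<n\leq e^\ell$ we have
\begin{equation}\label{UX}
|U(n)-SX(n)|\leq M+\ell^2M\leq W/2 .
\end{equation}

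\subsubsection{The fine layer}
A \emph{cell} is a pair $\kappa=(p,\{r,-r\})$, where $p\in\cP$ and $r$ is a nonzero residue modulo $p$. An integer $n$ \emph{lies in} this cell if $n\equiv\pm r\pmod p$. Attach to the cells independent random variables $\varepsilon_\kappa\in\{0,1\}$ with $\P(\varepsilon_\kappa=1)=\beta$, independent of the $a_q$. Put $\varepsilon_p(n)=\varepsilon_\kappa$ if $n$ lies in the cell $\kappa$ of modulus $p$, and $\varepsilon_p(n)=0$ if $p$ divides $n$. Define
\[
Y(n)=\sum_{p\in\cP}\varepsilon_p(n),\qquad \omega(n)=\big|\{p\in\cP:p\mid n\}\big| .
\]

\subsubsection{The function $\Psi$}
We set
\begin{equation}\label{Psi}
\Psi=U+Y+h\omega-W^2=\sum_{q\in\cQ}u_q+\sum_{p\in\cP}\big(\varepsilon_p+h\one_{p\Z}-\beta\big).
\end{equation}
This function is even, periodic and integer valued, and
\[
\Psi(0)\leq M(S+\ell M)+hP\leq\ell^{487}.
\]

\begin{lemma}\label{pd}
Whatever the values of the $a_q$, the function $\Psi$ is positive-definite with probability $1-o(1)$ as $\ell\to\infty$.
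\end{lemma}

\begin{proof}
The function $u_q$ is the sum of three even functions of period $q$. The first is a positive multiple of a cosine, and has nonnegative Fourier coefficients. The second is the rounding error; it is bounded by $1$, so its coefficients lie in $[-1,1]$. The third is $q\one_{q\Z}$, all of whose coefficients are equal to $1$. Hence $u_q$ is positive-definite.

For $\xi\in\Z/p\Z$, the Fourier coefficient of $\varepsilon_p+h\one_{p\Z}-\beta$ at $\xi$ is $(h-\beta+\Sigma_{p,\xi})/p$, where
\[
\Sigma_{p,\xi}=\sum_{r=1}^{(p-1)/2}2\cos\frac{2\pi\xi r}p\,\big(\varepsilon_p(r)-\beta\big).
\]
The terms of this sum are independent, centered and bounded by $2$. The sum of their variances is at most $2\beta p\leq2\ell W^2$. By Bernstein's inequality,
\[
\P\big(\Sigma_{p,\xi}\leq-(h-1)\big)\leq\exp\Big(-\frac{(h-1)^2}{4\ell W^2+4h/3}\Big)\leq e^{-\ell/5}.
\]
There are at most $\ell P^2$ pairs $(p,\xi)$, and $\ell P^2e^{-\ell/5}\to0$.
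\end{proof}

\subsection{The coarse layer: approaching the level}

Call an integer $n$, with $0<n\leq e^\ell$, \emph{admissible} if
\[
|U(n)+h\omega(n)|\leq W .
\]
This property depends only on the $a_q$. Put $t(n)=-h\omega(n)/S$. This number is not random, and it lies in $[-1,0]$ by \eqref{omega}. By \eqref{UX},
\begin{equation}\label{suff}
|X(n)-t(n)|\leq\frac1{2\ell^2}\quad\Longrightarrow\quad n\text{ is admissible}.
\end{equation}
By a \emph{Sidon set} we mean a set of integers whose positive differences are pairwise distinct.

\begin{lemma}\label{coarse}
With probability $1-o(1)$, every Sidon set $B\subset I$ with $\ell^4$ elements has an admissible difference.
\end{lemma}

\begin{proof}
There are at most $e^{\ell^5}$ such sets. It is therefore enough to show that a given one has no admissible difference with probability at most $2e^{-c\ell^6}$. Let $n_1,\dots,n_k$ be its positive differences, so that $\ell^8/3\leq k\leq\ell^8/2$. Put $t_i=t(n_i)$ and $\rho=1/(4\ell^2)$.

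\smallskip\noindent\emph{Removing a few primes.}
Let $\cQ'$ be the set of the $q\in\cQ$ which divide none of the $k^2$ nonzero integers $n_i$ and $n_i\pm n_j$ ($i<j$). By \eqref{omega}, $|\cQ\setminus\cQ'|\leq\ell^{17}$. For $q\in\cQ'$, consider the random vector
\[
Z_q=\Big(\sqrt{2/M}\,\cos\frac{2\pi a_qn_i}q\Big)_{1\leq i\leq k}\in\R^k ,
\]
and put $Z=\sum_{q\in\cQ'}Z_q$. The $i$-th coordinate of $Z$ differs from $X(n_i)$ by at most $\sqrt{2/M}\,\ell^{17}\leq\rho$. By \eqref{suff}, if no $n_i$ is admissible, then for every $i$ this coordinate is at distance more than $\rho$ from $t_i$.

Fix once and for all a smooth function $g$ with $\one_{[-1/2,1/2]}\leq g\leq\one_{[-1,1]}$, and define
\[
F(x)=\exp\Big(-\sum_{i=1}^kg\Big(\frac{x_i-t_i}\rho\Big)\Big),\qquad x\in\R^k .
\]
If no $n_i$ is admissible, then $F(Z)=1$. So the probability of this event is at most $\E F(Z)$.

\smallskip\noindent\emph{Replacement.}
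Let $q\in\cQ'$. Since $q$ is odd, orthogonality of the characters of $\Z/q\Z$ shows that $Z_q$ has mean $0$ and covariance matrix $M^{-1}\mathrm{Id}$. Let $Z'_q$ be a vector whose coordinates are independent and uniform in $\{\pm M^{-1/2}\}$, all the vectors $Z_q$, $Z_q'$ being independent. Then $Z'_q$ has the same mean and covariance as $Z_q$. The coordinates of both vectors are bounded by $b=\sqrt{2/M}$. Put
\[
\eta=kb/\rho\leq3\ell^{-21},\qquad\text{so that}\qquad M\eta^3\leq27/\ell .
\]

Let $x,z\in\R^k$ with $\|z\|_\infty\leq b$, and let $G(\tau)=\log F(x+\tau z)$. For $j=1,2,3$ we have $G^{(j)}=O(k(b/\rho)^j)=O(\eta^j)$. Hence, for $0\leq\tau\leq1$,
\[
(e^{G})'''=(G'''+3G'G''+G'^3)\,e^{G}=O(\eta^3)\,F(x).
\]
Taylor's formula gives
\[
F(x+z)=F(x)\big(1+L_x(z)+Q_x(z)+O(\eta^3)\big),
\]
where $L_x$ is a linear form and $Q_x$ is a quadratic form, with $Q_x(z)=O(\eta^2)$. The expectations of $L_x$ and $Q_x$ are the same for $z=Z_q$ and for $z=Z'_q$. It follows that, uniformly in $x$,
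\[
\E F(x+Z_q)\leq\big(1+O(\eta^3)\big)\,\E F(x+Z'_q).
\]
We replace the vectors $Z_q$ by the $Z'_q$ one at a time, conditioning each time on all the others. With $Z'=\sum_{q\in\cQ'}Z'_q$, we obtain
\[
\E F(Z)\leq\big(1+O(\eta^3)\big)^M\,\E F(Z')\leq2\,\E F(Z').
\]

\smallskip\noindent\emph{Conclusion.}
The coordinates of $Z'$ are independent. Each of them is $M^{-1/2}$ times a sum of $|\cQ'|$ random signs, with $M/2\leq|\cQ'|\leq M$. We have $|t_i|\leq1$, and $M^{-1/2}=o(\rho)$. By the Berry--Esseen theorem, the $i$-th coordinate is therefore within $\rho/2$ of $t_i$ with probability at least $c\rho$. On this event the $i$-th factor of $F(Z')$ is $e^{-1}$, and it is always at most $1$. Thus
\[
\E F(Z')\leq\big(1-(1-e^{-1})c\rho\big)^k .
\]
Since $\rho k\geq\ell^6/12$, this proves the lemma.
\end{proof}

\subsection{The fine layer: hitting the level}

\begin{lemma}\label{fine}
Let $k=\ell^{142}$. Let $n_1,\dots,n_k$ be distinct elements of $I$, and let $y_1,\dots,y_k$ be integers such that $|y_i-W^2|\leq W+1$. Then
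\[
\P\big(Y(n_i)\neq y_i\text{ for all }i\big)\leq2e^{-c\ell^{77}} .
\]
\end{lemma}

\begin{proof}
We have $Y(n_i)=\sum\varepsilon_\kappa$, the sum being over the cells containing $n_i$. By \eqref{omega}, there are between $P-\ell$ and $P$ such cells. Let $\nu(\kappa)$ be the number of the $n_i$ which lie in the cell $\kappa$.

If $n_i$ and $n_j$ ($i\neq j$) lie in the same cell of modulus $p$, then $p$ divides $n_i-n_j$ or $n_i+n_j$. So they have at most $2\ell$ cells in common. Consequently, for every $i$,
\begin{equation}\label{mult}
\sum_{\kappa\ni n_i}\big(\nu(\kappa)-1\big)\leq2\ell k .
\end{equation}
Put $v=2\ell k/W=2\ell^{78}$. We say that a cell is \emph{private} if $\nu(\kappa)=1$, \emph{light} if $2\leq\nu(\kappa)\leq v$, and \emph{heavy} if $\nu(\kappa)\geq v+1$.

\smallskip\noindent\emph{Heavy cells.}
By \eqref{mult}, each $n_i$ lies in at most $2\ell k/v=W$ heavy cells. Their contribution to $Y(n_i)$ is thus always at most $W$.

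\smallskip\noindent\emph{Light cells.}
By \eqref{mult}, the total number of light cells is at most $2\ell k^2=2\ell^{285}$. The probability that at least $\ell^{77}$ of them have $\varepsilon_\kappa=1$ is at most
\[
(2\ell^{285}\beta)^{\ell^{77}}=(2\ell^{-5})^{\ell^{77}}\leq e^{-\ell^{77}} .
\]
We fix the values of $\varepsilon_\kappa$ on all the light and heavy cells, outside this exceptional event. The contribution of the light cells to $\sum_iY(n_i)$ is then at most $\ell^{77}v=2\ell^{155}$. Their contribution to $Y(n_i)$ therefore exceeds $W$ for at most $2\ell^{90}\leq k/2$ indices $i$. So there is a set $J$ of at least $k/2$ indices $i$ for which the total contribution $s_i$ of the light and heavy cells satisfies $0\leq s_i\leq2W$.

\smallskip\noindent\emph{Private cells.}
Conditionally on the values that we have fixed, the variables $Y(n_i)-s_i$, for $i\in J$, are independent, since they involve disjoint sets of cells. Each of them is binomial with success probability $\beta$. By \eqref{mult}, its number of trials is between $P-\ell-2\ell k$ and $P$. Its mean thus lies in $[W^2-1,W^2]$, and its variance in $[W^2/2,W^2]$.

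The integer $y_i-s_i$ is within $4W$ of this mean. By the local de Moivre--Laplace theorem (that is, by Stirling's formula), the equality $Y(n_i)=y_i$ has conditional probability at least $c/W$. Hence the conditional probability that it fails for all $i\in J$ is at most
\[
(1-c/W)^{k/2}\leq e^{-c\ell^{77}/2}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Fix values of the $a_q$ for which the conclusion of Lemma \ref{coarse} holds. Put $s=\ell^4$ and $m=\ell^{75}$.

Let $B\subset I$ be a Sidon set with $m$ elements. Each of its subsets of size $s$ contains a pair with an admissible difference. By double counting, the number of such pairs in $B$ is at least
\[
\binom m2\Big/\binom s2\geq\frac{m^2}{s^2}=\ell^{142}.
\]
Since $B$ is a Sidon set, it has $k=\ell^{142}$ distinct admissible differences $n_1,\dots,n_k$. The integers
\[
y_i=W^2-1-U(n_i)-h\omega(n_i)
\]
do not depend on the $\varepsilon_\kappa$, and they satisfy $|y_i-W^2|\leq W+1$. By \eqref{Psi}, $Y(n_i)=y_i$ if and only if $\Psi(n_i)=-1$. Lemma \ref{fine} shows that $\Psi$ omits the value $-1$ on $B-B$ with probability at most $2e^{-c\ell^{77}}$.

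There are at most $e^{\ell m}=e^{\ell^{76}}$ sets $B$. Together with Lemma \ref{pd}, this shows that we can choose the $\varepsilon_\kappa$ so that $\Psi$ is positive-definite and takes the value $-1$ on $B-B$ for every Sidon set $B\subset I$ of size $m$.

It remains to check that a set $A\subset I$ with at least $m^3=\ell^{225}$ elements contains such a set. Let $B\subset A$ be a Sidon set with $j<m$ elements. We can add to $B$ any integer which is not of the form $b+b'-b''$ or $(b+b')/2$, with $b,b',b''\in B$. This excludes at most $j^3+j^2<m^3$ integers, so some element of $A$ can be added. \qed

\section{A single set for all scales}\label{Zd}

We now prove Theorem \ref{A}, with $C=4000$. The scales will grow fast enough for the losses incurred at the successive steps to multiply to a fixed power of the last one.

\subsection{The set}

Fix an integer $\ell_0\geq2^d$, so large that Theorem \ref{C} applies to every $\ell\geq\ell_0$. For $j\geq0$, put
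\[
\ell_j=\ell_0^{2^j},\qquad N_j=\lfloor e^{\ell_j/d}\rfloor .
\]
Note that
\begin{equation}\label{prod}
\ell_1\ell_2\cdots\ell_j\leq\ell_j^2,
\qquad\text{and}\qquad
\ell_j\leq(d\log N)^2\ \text{ if } N>N_{j-1}.
\end{equation}
Let $\Psi_j$ be the function given by Theorem \ref{C} for $\ell=\ell_j$. The homomorphism
\[
L_j(n)=n_1+n_2N_j+\dots+n_dN_j^{d-1}
\]
maps $\{1,\dots,N_j\}^d$ bijectively onto a set of $N_j^d\leq e^{\ell_j}$ consecutive integers. The function $\Phi_j=\Psi_j\circ L_j$ is even and positive-definite on $\Z^d$. It takes the value $-1$ on the difference set of every subset of $\{1,\dots,N_j\}^d$ with at least $\ell_j^{225}$ elements. We define
\[
D=\bigcup_{j\geq1}\big\{n\in\Z^d:\ N_{j-1}\leq|n|<N_j,\ \Phi_j(n)=-1\big\}.
\]
If $N\leq N_0$, then $\alpha(D,N)\leq N_0^d$ and $\gamma^+(D,N)=1$. In what follows we suppose that $N_{j-1}<N\leq N_j$ for some $j\geq1$.

\subsection{The recurrence constant}

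Let $A\subset\{1,\dots,N_j\}^d$ have no difference in $D$. Tile $\Z^d$ by cubes of side $N_{j-1}$. Each cube contains at most $\alpha(D,N_{j-1})$ points of $A$.

The cubes are indexed by $\Z^d$, and we divide them into $2^d$ classes according to their index modulo $2$. Given a class, choose one point of $A$ in each of its cubes which meets $A$. A nonzero difference $n$ of the chosen points satisfies $N_{j-1}\leq|n|<N_j$ and $n\notin D$, so $\Phi_j(n)\neq-1$. Also $\Phi_j(0)\geq0$. Hence fewer than $\ell_j^{225}$ points have been chosen. This shows that
\[
\alpha(D,N_j)\leq2^d\ell_j^{225}\,\alpha(D,N_{j-1})\leq\ell_j^{226}\,\alpha(D,N_{j-1}).
\]
By induction and \eqref{prod},
\[
\alpha(D,N)\leq\alpha(D,N_j)\leq N_0^d\,\ell_j^{452}\leq N_0^d\,(d\log N)^{904}.
\]

\subsection{The van der Corput constant}

Consider the function
\[
\Phi=\prod_{i=1}^j(1+\Phi_i)^2 .
\]
It is nonnegative, and it vanishes at every $n\in D$ with $|n|<N_j$. Expanding the product, we see that $\Phi-1$ is positive-definite. By the Bochner--Herglotz theorem, $\Phi$ is the Fourier transform of $\delta_0+\tau$, where $\tau$ is a positive measure on $\T^d$. The total mass of $\delta_0+\tau$ is
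\[
\Phi(0)\leq\prod_{i=1}^j(1+\ell_i^{487})^2\leq\prod_{i=1}^j\ell_i^{1000}\leq\ell_j^{2000}\leq(d\log N)^{4000}.
\]
The probability measure $(\delta_0+\tau)/\Phi(0)$ shows that
\[
\gamma^+(D,N)\geq(d\log N)^{-4000}.
\]
This completes the proof of Theorem \ref{A}. \qed

\section{Cyclic groups and the theta function}\label{cyclic}

For a finite graph $G$, the number $\vartheta(G)$ is the maximum of $\sum_{x,y}B_{xy}$ over the real positive semidefinite matrices $B$ of trace $1$, indexed by the vertices, such that $B_{xy}=0$ whenever $x$ and $y$ are adjacent. The number $\vartheta'(G)$ is defined in the same way, with the additional requirement that all the entries of $B$ be nonnegative.

\begin{proof}[Proof of Theorem \ref{B}]
Let $\ell=\lceil\log N\rceil$ and $H=\lfloor N/2\rfloor$, and let $\Psi$ be given by Theorem \ref{C}. The function $\Delta(n)=\max(0,1-|n|/H)$ is positive-definite on $\Z$, and its sum is $H$. Put
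\[
f=(1+\Psi)^2\Delta .
\]
This function is nonnegative, even and positive-definite. The function $f-\Delta=(2\Psi+\Psi^2)\Delta$ is positive-definite and finitely supported, so its sum is nonnegative. Hence $\sum_nf(n)\geq H$.

The support of $f$ lies in $(-H,H)$, on which reduction modulo $N$ is injective. We can thus regard $f$ as a function on $\Z/N\Z$. It is still positive-definite, because its Fourier coefficients are proportional to values of the nonnegative trigonometric polynomial $\sum_nf(n)e(nx)$.

Let $G$ be the Cayley graph in which $x$ and $y$ are adjacent when $f(x-y)=0$. The matrix $B_{xy}=f(x-y)/(Nf(0))$ gives
\[
\vartheta'(G)\geq\frac{H}{f(0)}\geq\frac N{3\ell^{1000}} .
\]
Finally, $\Z/N\Z$ is the union of three arcs, each consisting of at most $H$ consecutive residues. By Theorem \ref{C}, any $\ell^{225}$ points in one arc include two adjacent vertices. So $\alpha(G)\leq3\ell^{225}$.
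\end{proof}

\begin{remark}
Since $G$ is vertex transitive, $\vartheta(G)\vartheta(\overline G)=N$ by \cite{Lo}, where $\overline G$ is the complement of $G$. So the lower bound $\vartheta(\overline G)$ for the chromatic number of $G$ is at most $(\log N)^C$. The chromatic number itself is at least $N/\alpha(G)\geq N/(\log N)^C$.
\end{remark}

\section{Questions}\label{questions}

By Proposition \ref{elementary}, a set $D$ which is not vdC satisfies $\alpha(D,N)+1\geq N^{\delta}$ for some $\delta>0$ and all $N$. Our method does not reach this range, because the fine layer makes $\Psi(0)$ unbounded.

\begin{question}
Given $\delta>0$, is there a set $D\subset\Z$ which is not a vdC set and satisfies $\alpha(D,N)=O(N^\delta)$?
\end{question}

\begin{question}
What is the infimum of the admissible values of $C$ in Theorem \ref{A}? Proposition \ref{elementary} shows that it is at least $1$.
\end{question}

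\begin{question}
Does Theorem \ref{B} hold, with a uniform exponent, in every sufficiently large finite abelian group?
\end{question}

\end{document}
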